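\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, geometry, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}
\renewcommand{\Pr}{\mathbb P}

\title{Linear size hash functions achieving exponentially small bias\\ and optimal size $t$-wise independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\newpage

\begin{abstract}
We determine the circuit complexity of $t$-wise independent hashing up to an absolute constant. For all $n,r\ge1$ and $2\le t\le 2^n$, the smallest Boolean circuit that maps a key and an $n$-bit input to an exactly $t$-wise independent $r$-bit value has $\Theta(t(r+n-\log t))$ gates. This was known for constant $t$, by a construction whose size grows as $t^7(n+r)$.

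The upper bound comes from a more general construction. We sample circuits of size $O(n+r+\kappa)$ and logarithmic depth whose \emph{entire truth table} has bias at most $2^{-\kappa}$. In particular, linear size suffices for bias $2^{-n}$, where earlier constructions had quasi-linear size. As an application, we obtain almost $t$-wise independent permutations with multiplicative error $2^{-\kappa}$ and size $O(tn+\kappa)$, for $t$ up to $2^{0.99n}$.

Our approach is accumulator-based, like the fast codes with fast duals of Brehm and Resch. We run one accumulator over the key, and let randomly chosen bits of an encoding of the input rescale its state. A parity test then evolves under a dual accumulator. We show that its algebraic degree drifts upwards, because every step is invertible and unlikely to lose degree. The construction is randomized, with exponentially small failure probability.
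\end{abstract}

\section{Introduction}\label{sec:intro}

A uniformly random function $f:\F_2^n\to\F_2^r$ takes $r2^n$ bits to describe. The purpose of hashing is to replace it by a function with a short key, while keeping the statistical properties that an application needs. The most widely used such property is bounded independence~\cite{WC81}.

\begin{definition}[$t$-wise independence]
A circuit $H(c,x)$ with key $c$, input $x\in\F_2^n$ and output in $\F_2^r$ is \emph{$t$-wise independent} if, for all distinct $x_1,\dots,x_t$ and a uniformly random key $c$, the tuple $(H(c,x_1),\dots,H(c,x_t))$ is uniform over $(\F_2^r)^t$.
\end{definition}

For $2\le t\le 2^n$, the shortest possible key has length proportional to
\[
S=S(n,r,t):=t\,(r+n-\log t)\ .
\]
A circuit has to read its key, so the best size one could hope for is $O(S)$. For $r=n$ this is $O(tn)$. The textbook construction evaluates a random polynomial of degree less than $t$ over $\F_{2^n}$. It uses $t-1$ field multiplications, for which no linear size circuits are known. Mansour, Nisan and Tiwari~\cite{MNT93} conjectured that size $\Omega(n\log n)$ is needed already for $t=2$, and this was refuted by Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS08}. Brehm, Ishai and Resch~\cite{BIR26} recently worked out the extension to every constant $t$. Their size grows as $t^7$, which leaves open whether $O(S)$ can be reached when $t$ grows.

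A second basic property constrains all values of the function at once, but only through their parities~\cite{NN93}.

\begin{definition}[Small bias]
A \emph{test} is a function $T:\F_2^n\to\F_2^r$. Its outcome on $f:\F_2^n\to\F_2^r$ is the bit $\langle T,f\rangle:=\sum_x\langle T(x),f(x)\rangle$. A random function $f$ is \emph{$\eps$-biased} if $|\E(-1)^{\langle T,f\rangle}|\le\eps$ for every nonzero test $T$.
\end{definition}

Exponentially small bias is one of the few guarantees that can be proved for candidate pseudorandom functions. It is known to be achievable in quasi-linear size~\cite{MV15,AR16}, again through arithmetic in a large field. Our goal is to remove the overhead for both properties. That is, we ask for:
\begin{itemize}
\item exact $t$-wise independence with $O(S)$ gates, for every $t$;
\item bias $2^{-n}$ with $O(n)$ gates;
\item logarithmic depth in both cases.
\end{itemize}

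\subsection{Our results}

One construction meets all three demands. Hidden constants are absolute unless they carry a subscript.

\begin{theorem}\label{thm:twise}
Let $n,r\ge1$ and $2\le t\le2^n$, and let $S=t(r+n-\log t)$.
\begin{itemize}
\item There is a $t$-wise independent circuit of size $O(S)$ and depth $O(\log S)$. A randomized algorithm running in expected time $S^{O(1)}$ outputs one, except with probability $2^{-S}$.
\item Every $t$-wise independent circuit has at least $S/13$ gates.
\end{itemize}
\end{theorem}

The lower bound follows from the classical bound on the key length, so the new part is the upper bound. Table~\ref{tab:compare} compares it with earlier constructions.

\begin{table}[ht]
\centering
\begin{tabular}{l|ccc}
 & range of $t$ & size & explicit\\\hline
Polynomials~\cite{WC81} & all & $O(t\,\mathsf M(n))$ & yes\\
Ishai et al.~\cite{IKOS08} & $t=2$ & $O(n)$ & yes\\
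Brehm, Ishai and Resch~\cite{BIR26} & general $t$ & $O(t^7n)$ & yes\\
Theorem~\ref{thm:twise} & all & $\Theta(tn)$ & no
\end{tabular}
\caption{Exactly $t$-wise independent hashing from $n$ bits to $n$ bits. Here $\mathsf M(n)$ is the circuit size of multiplication in $\F_{2^n}$.}
\label{tab:compare}
\end{table}

\begin{theorem}\label{thm:bias}
For all integers $n,r,\kappa\ge1$, one can sample in expected polynomial time a circuit of size $O(n+r+\kappa)$ and depth $O(\log(n+r+\kappa))$ such that the function $f:\F_2^n\to\F_2^r$ it computes is $2^{-\kappa}$-biased.
\end{theorem}

This size is optimal when $r,\kappa=O(n)$. Indeed, the first output bit must sometimes have a truth table of odd weight, and then it depends on all $n$ inputs.

The two theorems use randomness differently. In Theorem~\ref{thm:twise} the circuit is sampled once and then fixed, and independence holds over the key alone. In Theorem~\ref{thm:bias} the bias is measured over the choice of the whole circuit, including its wiring.

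We now outline the idea. Brehm and Resch~\cite{BR26} build a linear time encodable code with a linear time encodable dual by alternating randomly permuted \emph{accumulators} (prefix sums) with their inverses. The dual of such an encoder is an encoder of the same kind. They follow a single statistic, the Hamming weight, through the rounds. Accumulation moves it in the desired direction, and they show that the inverse steps are unlikely to undo this progress.

We also use an accumulator, and our analysis resembles theirs but works on truth tables, with algebraic degree in place of Hamming weight. Let $\K$ be a field of characteristic two and constant size. We encode the input $x$ with a fast good binary code. We then accumulate the key symbols $c_i\in\K$, rescaling the state after each addition:
\[
u\ \longleftarrow\ (\alpha_i+y_i(x))\cdot(u+c_i)\ .
\]
Here $y_i(x)$ is a randomly chosen bit of the codeword, and $\alpha_i$ is a random element of $\K\setminus\F_2$. Transposing this recurrence gives another accumulator. It is driven by the test, and its state is a function $\eta:\F_2^n\to\K$. The test is exactly unbiased over the key as soon as $\eta$ reaches degree $n$.

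By the distance of the code, multiplying by $\alpha_i+y_i$ raises the degree of $\eta$ with constant probability. The danger is that one bad step erases the progress of many good ones, as multiplication by $y_i$ alone could do. This is why we take $\alpha_i\notin\F_2$. The multiplier then has an inverse, and that inverse also has degree one. So a bad step loses only one unit of degree, and a large enough $\K$ makes bad steps rare. After $O(n+\kappa)$ steps, each costing $O(1)$ gates, the degree has reached $n$ except with probability $2^{-\kappa}$.

\medskip
Using these functions as the round functions of a Feistel network gives the following.

\begin{theorem}\label{thm:perm}
Fix $\gamma\in(0,1)$. For all integers $n,\kappa\ge1$ and $1\le t\le2^{(1-\gamma)n}$, one can efficiently sample a permutation $\pi$ of $\F_2^n$, together with circuits of size $O_\gamma(tn+\kappa)$ for $\pi$ and $\pi^{-1}$, such that for all distinct $x_1,\dots,x_t$ and all distinct $z_1,\dots,z_t$,
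\[
\Pr\big[\pi(x_i)=z_i\text{ for all }i\big]=\frac{1\pm2^{-\kappa}}{2^n(2^n-1)\cdots(2^n-t+1)}\ .
\]
\end{theorem}

\subsection{Related work}

The closest works are~\cite{IKOS08,BIR26}. They encode the input, hash each symbol of the codeword separately, and compress the result with the transpose of a generator matrix. We keep their first and last step. Their middle step needs many positions at which all $t$ codewords differ, so the code must become more redundant as $t$ grows. Our accumulator works with one code for every $t$. On the other hand, the construction of~\cite{BIR26} is explicit, covers all finite fields, and has algebraic degree $\log t$ over $\F_2$. We claim none of these features. Fan, Li and Yang~\cite{FLY22} obtain size about $2n$ for approximate pairwise hashing, with circuits that depend on the key as in Theorem~\ref{thm:bias}. The line of work started by Siegel~\cite{Sie04} evaluates highly independent functions by a few look-ups in large tables. This is fast on a RAM, but a circuit has to pay for the tables.

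Small-bias spaces are due to Naor and Naor~\cite{NN93}, with algebraic constructions by Alon, Goldreich, H{\aa}stad and Peralta~\cite{AGHP92}. Miles and Viola~\cite{MV15} obtain exponentially many bits of exponentially small bias, each computable in quasi-linear size, from inversion in a large field. Applebaum and Raykov~\cite{AR16} build on their technique. To our knowledge, no construction of linear size was known. Boneh et al.~\cite{BIPSW18} propose candidate pseudorandom functions of linear size and conjectured exponential security, which mix arithmetic modulo two and three. Our function is related to theirs: the discrete logarithm of a product of our multipliers is an affine function of codeword bits modulo the odd number $|\K|-1$. The idea of following a degree under invertible maps also appears in proofs of relative property~(T)~\cite{Bur91,Sha99}, which influenced our analysis.

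Almost $t$-wise independent permutations were built from Feistel networks~\cite{LR88} by Naor and Reingold~\cite{NR99}, and with optimal key length by Kaplan, Naor and Reingold~\cite{KNR09}. Random reversible circuits achieve statistical error $\eps$ with $\tilde O(tn\log(1/\eps))$ gates~\cite{GHP25}, and constant multiplicative error with $\tilde O(tn^2)$ gates~\cite{CHH24}, for $t\le2^{cn}$ with a small constant $c$. Those circuits work in place, while ours use working space.

\subsection{Future directions}

The main question we leave is explicitness. We do not know how to find the circuit of Theorem~\ref{thm:twise} efficiently and deterministically, or how to certify a sampled one efficiently. It would also be interesting to combine its size with the optimal algebraic degree of~\cite{BIR26}.

For Theorem~\ref{thm:bias}, one could ask for a single circuit of size $O(n+r+\kappa)$ that receives all of its randomness as a key. Our proof needs each codeword position to be chosen independently of the past, and there are too many tests to fix these positions by a union bound. Lastly, we have made no attempt to optimize constants.

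\subsection{Organization}

Section~\ref{sec:prelims} collects the tools we need, and defines our functions and their duals. Section~\ref{sec:strategy} reduces Theorems~\ref{thm:twise} and~\ref{thm:bias} to two bounds on a single step of the dual accumulator. We prove these in Sections~\ref{sec:middle} and~\ref{sec:boundary}. Section~\ref{sec:crypto} contains the applications, including Theorem~\ref{thm:perm}. Two proofs that follow standard lines are given in Appendix~\ref{sec:deferred}.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base two. Circuits may use any Boolean gate with at most two inputs, and fan-out is unrestricted. The size of a circuit is its number of gates. The following lemma is immediate from Fourier inversion.

\begin{lemma}[XOR lemma]\label{lem:xor}
Let $Y$ be a random vector in $\F_2^k$ with $|\E(-1)^{\langle v,Y\rangle}|\le\eps$ for all $v\ne0$. Then $|\Pr[Y=y]-2^{-k}|\le\eps$ for all $y$. In particular, $Y$ is uniform if $\eps=0$.
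\end{lemma}

\subsection{Fast codes and accumulators}

Our circuits use two known results.

\begin{theorem}[Spielman~\cite{Spi96}]\label{thm:code}
There are a constant $\delta\in(0,1/2]$ and a polynomial time algorithm that, for each $k\ge1$, outputs a matrix $G_k\in\F_2^{\ell_k\times k}$ with $\ell_k=O(k)$, such that $G_kv$ has at least $\delta\ell_k$ nonzero entries for every nonzero $v\in\F_2^k$. It also outputs circuits of size $O(k)$ and depth $O(\log 2k)$ that multiply by $G_k$ and by $G_k^\top$.
\end{theorem}

The circuit for $G_k^\top$ comes from the usual transposition principle. One first bounds the fan-out of the XOR circuit for $G_k$, which preserves both estimates~\cite{HKP84}, and then reverses its wires.

\begin{theorem}[Ladner and Fischer~\cite{LF80}]\label{thm:prefix}
For every fixed finite monoid, there is a circuit of size $O(m)$ and depth $O(\log 2m)$ that takes elements $g_1,\dots,g_m$ and outputs all products $g_ig_{i+1}\cdots g_m$.
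\end{theorem}

\subsection{Algebraic degree}

Let $q$ be the least power of two with $q\ge2+16/\delta$. Put $\K=\F_q$, and let $\Tr:\K\to\F_2$ be the trace, which is $\F_2$-linear and onto. Every function $\eta:\F_2^n\to\K$ has a unique expansion
\[
\eta(x)=\sum_{I\subseteq[n]}\hat\eta(I)\,x^I\ ,\qquad x^I:=\prod_{j\in I}x_j\ ,
\]
with coefficients in $\K$. Its \emph{degree} is the largest $|I|$ with $\hat\eta(I)\ne0$, and $\deg0=-\infty$. We have $\deg(\eta\zeta)\le\deg\eta+\deg\zeta$. The same definitions apply to a test $T$, whose coefficients $\hat T(I)$ lie in $\F_2^r$.

We write $[\eta,\zeta]:=\sum_x\eta(x)\zeta(x)\in\K$. Since $\sum_xx^I=2^{n-|I|}$ vanishes in $\K$ unless $I=[n]$, we have $[\eta,1]=\hat\eta([n])$. Therefore
\begin{equation}\label{eq:top}
[\eta,1]\ne0\quad\Longleftrightarrow\quad\deg\eta=n\ .
\end{equation}

\subsection{Our functions}

\paragraph{Definition}
Fix $n$, $r$ and a number of steps $m$. For $a\in[\ell_n]$, let $y_a(x):=(G_nx)_a$. We view $y_a$ as a function to $\F_2\subseteq\K$, and it has degree at most one because $\K$ has characteristic two. For $b\in[\ell_r]$, let $g_b\in\F_2^r$ be row $b$ of $G_r$.

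A \emph{layout} is a sequence $\omega=(a_i,b_i,\alpha_i,\beta_i)_{i=1}^m$ with
\[
a_i\in[\ell_n]\ ,\qquad b_i\in[\ell_r]\ ,\qquad\alpha_i\in\K\setminus\F_2\ ,\qquad\beta_i\in\K\ .
\]
In a \emph{random} layout, all $4m$ entries are uniform and independent. A \emph{key} is a vector $c\in\K^m$, written with $m\log q$ bits. Given a layout and a key, define functions $u_i:\F_2^n\to\K$ by
\begin{equation}\label{eq:primal}
u_{m+1}:=0\ ,\qquad u_i:=(\alpha_i+y_{a_i})\,(u_{i+1}+c_i)\qquad(i=m,\dots,1)\ .
\end{equation}
Our hash function is
\[
H_\omega(c,x):=\sum_{i=1}^m\Tr\big(\beta_iu_i(x)\big)\,g_{b_i}\ \in\F_2^r\ .
\]

\begin{proposition}\label{prop:size}
For every layout $\omega$, the map $(c,x)\mapsto H_\omega(c,x)$ has a circuit of size $O(n+r+m)$ and depth $O(\log(n+r+m))$. The circuit can be built from $\omega$ in polynomial time.
\end{proposition}

\begin{proof}
First compute $G_nx$. Step $i$ of~\eqref{eq:primal} applies an affine map of $\K$ to the state, and this map is determined by $c_i$ and one bit of $G_nx$. The affine maps of $\K$ form a monoid of constant size. Theorem~\ref{thm:prefix} therefore yields all the values $u_i(x)$, and then all the bits $\Tr(\beta_iu_i(x))$, in size $O(m)$ and depth $O(\log2m)$. For each $b\in[\ell_r]$, let $z_b$ be the sum of the bits with $b_i=b$. Balanced trees compute $z$ with $O(m+r)$ gates. The output is $G_r^\top z$.
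\end{proof}

\paragraph{The dual accumulator}
Given a test $T$ and $b\in[\ell_r]$, let $T_b(x):=\langle g_b,T(x)\rangle$. Define functions $\eta_i:\F_2^n\to\K$ by
\begin{equation}\label{eq:dual}
\eta_0:=0\ ,\qquad\eta_i:=(\alpha_i+y_{a_i})\,(\eta_{i-1}+\beta_iT_{b_i})\qquad(i=1,\dots,m)\ .
\end{equation}
This is the recurrence~\eqref{eq:primal} run in the opposite direction, with the test in place of the key. We say that $\omega$ \emph{misses} $T$ if $\deg\eta_i<n$ for all $i\in[m]$.

\begin{proposition}\label{prop:dual}
For every layout $\omega$, key $c$ and test $T$,
\[
\langle T,H_\omega(c,\cdot)\rangle=\Tr\Big(\sum_{i=1}^mc_i\,[\eta_i,1]\Big)\ .
\]
If $\omega$ misses $T$, this bit is zero for every key. Otherwise, it is uniform for a uniform key.
\end{proposition}

\begin{proof}
By $\F_2$-linearity of the trace, the left-hand side equals $\Tr\big(\sum_i\beta_i[T_{b_i},u_i]\big)$. Moving the factor $\alpha_i+y_{a_i}$ from one side of the pairing to the other gives
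\[
[\eta_{i-1}+\beta_iT_{b_i},\,u_i]=[\eta_i,\,u_{i+1}+c_i]\ .
\]
Hence $\beta_i[T_{b_i},u_i]=c_i[\eta_i,1]+[\eta_i,u_{i+1}]-[\eta_{i-1},u_i]$. When we sum over $i$, the last two terms telescope to zero, because $\eta_0=u_{m+1}=0$. This proves the identity.

By~\eqref{eq:top}, $\omega$ misses $T$ exactly when all the $[\eta_i,1]$ vanish. If one of them is nonzero, then $\sum_ic_i[\eta_i,1]$ is uniform in $\K$, so its trace is a uniform bit.
\end{proof}

\section{Proof strategy}\label{sec:strategy}

All of our upper bounds rest on the following estimate. It holds for every test, however large its support.

\begin{theorem}\label{thm:main}
For every nonzero test $T$, a random layout with $m$ steps misses $T$ with probability at most $2^n(1-\delta/8)^m$. In particular, this is at most $2^{-\kappa}$ when $m=\lceil8(n+\kappa)/\delta\rceil$.
\end{theorem}

Let us first see how it implies the results stated in the introduction.

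\begin{proof}[Proof of Theorem~\ref{thm:bias}]
Take $m=\lceil8(n+\kappa)/\delta\rceil$ and $f=H_\omega(c,\cdot)$, with a random layout and a uniform key. By Proposition~\ref{prop:dual}, $\E(-1)^{\langle T,f\rangle}$ equals the probability that $\omega$ misses $T$. For $T\ne0$ this is at most $2^{-\kappa}$. Proposition~\ref{prop:size} gives the size and depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twise}]
Since $t\le S$, the number of tests supported on at most $t$ inputs is at most
\[
\binom{2^n}{t}2^{rt}\le\Big(\frac{e2^n}{t}\Big)^t2^{rt}\le2^{S+2t}\le2^{3S}\ .
\]
Apply Theorem~\ref{thm:main} with $\kappa=\lceil4S\rceil$. Except with probability $2^{-S}$, a random layout misses none of the nonzero tests among these. Fix such a layout $\omega$ and distinct inputs $x_1,\dots,x_t$. By Proposition~\ref{prop:dual}, every nonzero parity of $(H_\omega(c,x_1),\dots,H_\omega(c,x_t))$ is uniform over the key. By Lemma~\ref{lem:xor}, so is the tuple itself.

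We have $r\le S$ and $n=(n-\log t)+\log t\le S$. So $m=O(S)$, and Proposition~\ref{prop:size} gives size $O(S)$ and depth $O(\log S)$. The lower bound is proved in Appendix~\ref{sec:deferred}.
\end{proof}

To prove Theorem~\ref{thm:main}, fix a nonzero test $T$ and put $D:=\deg T\in\{0,\dots,n\}$. Under a random layout, \eqref{eq:dual} is a Markov chain. One \emph{step} takes a state $\eta$ to
\[
\eta':=(\alpha+y_a)\,\zeta\ ,\qquad\text{where }\zeta:=\eta+\beta T_b\ ,
\]
for fresh uniform $a,b,\alpha,\beta$.

We would like the degree to drop by at most one per step. This can fail at degree $D$, where adding $\beta T_b$ may cancel $\eta$ completely. However, a later addition can restore degree $D$ just as quickly. We therefore treat all degrees below $D$ alike, and define the \emph{height} of a state and its one-step factor as
\[
h(\eta):=\max\{\deg\eta,\,D-1\}\ ,\qquad\rho(\eta):=\E\big[2^{h(\eta)-h(\eta')}\big]\ .
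\]
Let $p_\uparrow$ be the probability that $h(\eta')>h(\eta)$, and $p_\downarrow$ the probability that $h(\eta')<h(\eta)$. If a step from $\eta$ never lowers the height by more than one, then
\begin{equation}\label{eq:rho}
\rho(\eta)\le1-p_\uparrow/2+p_\downarrow\ .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z_i:=2^{n-h(\eta_i)}$ if $\eta_0,\dots,\eta_i$ all have degree below $n$, and let $Z_i:=0$ otherwise. Condition on the first $i-1$ steps, and split according to the degree of the state entering step $i$:
\[
\E[Z_i]\le\underbrace{\E\big[Z_{i-1}\,\rho(\eta_{i-1})\,\mathbf 1_{\deg\eta_{i-1}\le D}\big]}_{(*)}+\underbrace{\E\big[Z_{i-1}\,\rho(\eta_{i-1})\,\mathbf 1_{\deg\eta_{i-1}>D}\big]}_{(**)}\ .
\]
Only states of degree below $n$ contribute. Theorem~\ref{thm:middle} shows that $\rho\le1-\delta/8$ for those in $(**)$, and Theorem~\ref{thm:boundary} shows the same for those in $(*)$. Thus $\E[Z_i]\le(1-\delta/8)\E[Z_{i-1}]$.

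We start from $Z_0=2^{n-D+1}\le2^{n+1}$. If $\omega$ misses $T$, then $h(\eta_m)\le n-1$ and so $Z_m\ge2$. By Markov's inequality, this has probability at most $2^n(1-\delta/8)^m$. The last claim of the theorem follows from $1-\delta/8\le2^{-\delta/8}$.
\end{proof}

\section{Bounding $(**)$: states with degree above that of the test}\label{sec:middle}

In this range, adding $\beta T_b$ does not change the degree, so only the multiplication matters. The following lemma describes its effect. The first item uses the inverse of the multiplier, the second the size of the field, and the third the distance of the code.

\begin{lemma}\label{lem:multiply}
Let $\zeta:\F_2^n\to\K$ be nonzero of degree $d$. Let $\mu=\alpha+y_a$, where $\alpha\in\K\setminus\F_2$ and $a\in[\ell_n]$ are uniform and independent.
\begin{enumerate}
\item We always have $\deg(\mu\zeta)\ge d-1$.
\item $\Pr[\deg(\mu\zeta)<d]\le1/(q-2)$.
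\item If $d<n$, then $\Pr[\deg(\mu\zeta)>d]\ge\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a set $I$ of size $d$ with $\hat\zeta(I)\ne0$.
\begin{enumerate}
\item Since $y_a^2=y_a$ and the characteristic is two,
\[
(\alpha+y_a)(\alpha+1+y_a)=\alpha(\alpha+1)\ .
\]
This constant is nonzero because $\alpha\notin\F_2$. So $\mu$ has a pointwise inverse of degree at most one. From $\zeta=\mu^{-1}\cdot(\mu\zeta)$ we get $d\le1+\deg(\mu\zeta)$.

\item Fix $a$. The coefficient of $x^I$ in $\mu\zeta$ is $\alpha\hat\zeta(I)+\widehat{y_a\zeta}(I)$. It vanishes for at most one of the $q-2$ values of $\alpha$.

\item Choose $j_0\notin I$ and put $J:=I\cup\{j_0\}$. Define $v\in\K^n$ by $v_j:=\hat\zeta(J\setminus\{j\})$ for $j\in J$, and $v_j:=0$ otherwise. Then $v_{j_0}\ne0$.

As functions on $\F_2^n$, we have $x_jx^{I'}=x^{I'\cup\{j\}}$. Since $\hat\zeta(J)=0$, the coefficient of $x^J$ in $x_j\zeta$ is $v_j$, and its coefficient in $\alpha\zeta$ is zero. Hence the coefficient of $x^J$ in $\mu\zeta$ is
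\[
\sum_{j=1}^n(G_n)_{aj}\,v_j=(G_nv)_a\ .
\]
Take an $\F_2$-linear map $\varphi:\K\to\F_2$ with $\varphi(v_{j_0})=1$, and apply it to vectors entrywise. Then $\varphi(G_nv)=G_n\varphi(v)$ is the encoding of a nonzero binary vector. So $(G_nv)_a\ne0$ for at least a $\delta$ fraction of the positions $a$. For these positions, $\deg(\mu\zeta)\ge|J|=d+1$.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:middle}
If $D<\deg\eta<n$, then $\rho(\eta)\le1-\delta/8$.
\end{theorem}

\begin{proof}
Every $T_b$ has degree at most $D$, so $\deg\zeta=\deg\eta$ for all $b$ and $\beta$. Condition on $b$ and $\beta$, and apply Lemma~\ref{lem:multiply}. By the first item, $\deg\eta'\ge\deg\eta-1\ge D$. So height and degree agree for both $\eta$ and $\eta'$, and the height drops by at most one. The other two items give $p_\downarrow\le1/(q-2)\le\delta/16$ and $p_\uparrow\ge\delta$. By~\eqref{eq:rho}, $\rho(\eta)\le1-\delta/2+\delta/16\le1-\delta/8$.
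\end{proof}

\section{Bounding $(*)$: states with degree at most that of the test}\label{sec:boundary}

Near the bottom of the range of heights, the addition matters too. This is where we use the distance of the output code $G_r$.

\begin{lemma}\label{lem:add}
Let $\zeta=\eta+\beta T_b$, where $\beta\in\K$ and $b\in[\ell_r]$ are uniform and independent.
\begin{enumerate}
\item If $\deg\eta=D$, then $\Pr[\deg\zeta=D]\ge1-1/q$.
\item If $\deg\eta<D$, then $\Pr[\deg\zeta=D]\ge\delta(1-1/q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\deg\zeta\le D$, and for every $I$ we have
\[
\hat\zeta(I)=\hat\eta(I)+\beta\,\big(G_r\hat T(I)\big)_b\ .
\]
For the first item, take $I$ of size $D$ with $\hat\eta(I)\ne0$. For each $b$, at most one $\beta$ makes $\hat\zeta(I)$ vanish.

For the second item, take $I$ of size $D$ with $\hat T(I)\ne0$. Now $\hat\eta(I)=0$. The entry $(G_r\hat T(I))_b$ is nonzero with probability at least $\delta$, and independently $\beta\ne0$ with probability $1-1/q$.
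\end{proof}

\begin{theorem}\label{thm:boundary}
If $\deg\eta\le D$ and $\deg\eta<n$, then $\rho(\eta)\le1-\delta/8$.
\end{theorem}

\begin{proof}
Here $h(\eta)\le D$, and no state has height below $D-1$. So the height drops by at most one, and~\eqref{eq:rho} applies. It suffices to show that $p_\uparrow\ge\delta/2$ and $p_\downarrow\le\delta/8$. We apply Lemma~\ref{lem:add} to $(b,\beta)$, and then Lemma~\ref{lem:multiply} to the independent pair $(a,\alpha)$.

Suppose first that $\deg\eta=D$, so that $D<n$. The height rises if $\zeta$ has degree $D$ and the multiplication raises the degree. It can only drop if $\zeta$ has lower degree, or if $\zeta$ has degree $D$ and the multiplication lowers it. Thus
\[
p_\uparrow\ge\Big(1-\frac1q\Big)\delta\ge\frac\delta2\ ,\qquad p_\downarrow\le\frac1q+\frac1{q-2}\le\frac\delta8\ .
\]

Suppose now that $\deg\eta<D$. Then $h(\eta)=D-1$, so $p_\downarrow=0$. The height rises if $\zeta$ has degree $D$ and the multiplication does not lower it. Since $q\ge34$,
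\[
p_\uparrow\ge\delta\Big(1-\frac1q\Big)\Big(1-\frac1{q-2}\Big)\ge\frac\delta2\ .\qedhere
\]
\end{proof}

\section{Cryptographic applications}\label{sec:crypto}

The guarantees in this section are unconditional. We make no claim that our functions are pseudorandom against general efficient distinguishers.

\subsection{Almost independence, fingerprints and low degree tests}

\begin{corollary}\label{cor:apps}
Let $n,r,t,d,\kappa$ be positive integers. Each of the following is achieved by an efficiently samplable random function $f$ on $\F_2^n$ with circuits of the stated size.
\begin{enumerate}
\item With $r$ output bits and size $O(n+tr+\kappa)$: for all distinct $x_1,\dots,x_t$, the tuple $(f(x_1),\dots,f(x_t))$ takes each value with probability $(1\pm2^{-\kappa})2^{-tr}$.
\item With $\kappa+1$ output bits and size $O(n+\kappa)$: for any two different sets $A,B\subseteq\F_2^n$, we have $\sum_{x\in A}f(x)=\sum_{x\in B}f(x)$ with probability at most $2^{-\kappa}$.
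\item With one output bit and size $O(d(n+2^d\kappa))$: for every polynomial $p$ of degree at most $d$ over $\F_2$ in the $2^n$ entries of the truth table, $\E(-1)^{p(f)}$ is within $2^{-\kappa}$ of its value for a uniformly random function.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item, use Theorem~\ref{thm:bias} with bias $2^{-tr-\kappa}$ and apply Lemma~\ref{lem:xor}.

For the second, use bias $2^{-\kappa-1}$, and let $Y$ be the sum of $f$ over the symmetric difference of $A$ and $B$. Every nonzero parity of $Y$ is a nonzero test on $f$. So Lemma~\ref{lem:xor} gives $\Pr[Y=0]\le2\cdot2^{-\kappa-1}$.

For the third, Viola~\cite{Vio09} proved that the sum of $d$ independent $\eps$-biased strings fools polynomials of degree $d$, in the stated sense, with error $16\eps^{1/2^{d-1}}$. Add $d$ independent functions of bias $\eps=2^{-(\kappa+4)2^{d-1}}$.
\end{proof}

In the first item the costs of $n$ and $t$ are added rather than multiplied. For example, almost $n$-wise independent bits cost only $O(n)$ gates. The second item is a fingerprint for sets of any size, which is updated with $O(n+\kappa)$ gates when an element is inserted or removed. Fingerprints of this kind underlie the offline memory checker of Blum et al.~\cite{BEGKN94}. The third item shows that no polynomial of constant degree distinguishes the truth tables of our linear size circuits from random ones, even with advantage $2^{-n}$.

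\subsection{Almost $t$-wise independent permutations}

We now prove Theorem~\ref{thm:perm}. Its multiplicative guarantee applies to every transcript of at most $t$ queries. It therefore gives a block cipher against which any adversary making $t$ adaptive encryption or decryption queries has advantage at most $2^{-\kappa}$.

Split the $n$ coordinates into $k$ nonempty blocks of sizes $n_1,\dots,n_k\le\lceil n/k\rceil$. A \emph{round of type $j$} with round function $f:\F_2^{n-n_j}\to\F_2^{n_j}$ adds to block $j$ the value of $f$ on the other blocks. Every round is its own inverse. A \emph{sweep} consists of rounds of types $1,\dots,k$ in this order, and all round functions are independent. Let $\Omega$ be the set of $t$-tuples of distinct points of $\F_2^n$.

For uniformly random round functions, the coupling method of~\cite{MRS09,HR10} gives the following bound. We include a proof in Appendix~\ref{sec:deferred}.

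\begin{lemma}\label{lem:feistel}
After $2s$ sweeps with uniformly random round functions, the image of any tuple in $\Omega$ is within total variation distance $t\big(2kt\,2^{\lceil n/k\rceil-n}\big)^s$ of the uniform distribution on $\Omega$.
\end{lemma}

One could now substitute $t$-wise independent round functions. But to get multiplicative error from this bound we need order $t$ sweeps, which would cost order $t^2n$ gates. Small bias lets us pay only $O(n)$ gates per round, for every $t$. The reason is the standard link between small bias and expansion in abelian groups~\cite{AR94}. Below, $\|\cdot\|$ is the spectral norm.

\begin{lemma}\label{lem:round}
Let $R$ and $R'$ be the transition matrices on $\Omega$ of a round of type $j$, with a uniform and an $\eps$-biased round function respectively. Then $\|R-R'\|\le\eps$.
\end{lemma}

\begin{proof}
Let $M_f$ be the permutation matrix on $\Omega$ of the round with function $f$. Then $M_fM_{f'}=M_{f+f'}$, so these matrices form a unitary representation of the additive group of round functions. Hence $\mathbb C^\Omega$ is an orthogonal sum of subspaces indexed by tests $T$, and $M_f$ acts on the subspace of $T$ as the scalar $(-1)^{\langle T,f\rangle}$. For $T=0$, both $R$ and $R'$ act as the identity. For $T\ne0$, $R$ acts as zero and $R'$ as a scalar of absolute value at most $\eps$.
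\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Put $k=\lceil4/\gamma\rceil$ and $s=\lceil6/\gamma\rceil$. We may assume that $n\ge k$ and $2^{\gamma n/4}\ge4k$. Otherwise $n=O_\gamma(1)$, and a uniformly random permutation has size $O_\gamma(1)$. Now
\[
2kt\,2^{\lceil n/k\rceil-n}\le4k\,2^{-3\gamma n/4}\le2^{-\gamma n/2}\ ,
\]
so the distance in Lemma~\ref{lem:feistel} is at most $2^n\cdot2^{-3n}=2^{-2n}$.

Let $P$ be the transition matrix of $2s$ sweeps with uniform round functions, and let $U$ have all entries equal to $1/|\Omega|$. The rows of $P-U$ have $\ell_1$-norm at most $2\cdot2^{-2n}$. Its columns have $\ell_1$-norm at most $2$, because $P$ is doubly stochastic. The spectral norm is at most the geometric mean of these two bounds, so $\|P-U\|\le2\cdot2^{-n}$.

Replace each of the $2ks$ round functions by an independent function from Theorem~\ref{thm:bias} of bias at most $2^{-n}/(2ks)$. Call the new transition matrix $Q$. This network has size $O_\gamma(n)$. The transition matrix of any round has norm at most one, so replacing the rounds one at a time and using Lemma~\ref{lem:round} gives $\|Q-P\|\le2^{-n}$. As $n\ge4$,
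\[
\|Q-U\|\le3\cdot2^{-n}\le2^{-n/2}\ .
\]

Let $\pi$ be the composition of $L=2t+\lceil2\kappa/n\rceil$ independent copies of the network. Since $QU=UQ=U^2=U$, we have $Q^L-U=(Q-U)^L$. Every entry of this matrix has absolute value at most
\[
2^{-nL/2}\le2^{-tn-\kappa}\le2^{-\kappa}/|\Omega|\ ,
\]
which is the claimed estimate. The size is $O_\gamma(nL)=O_\gamma(tn+\kappa)$. Running the rounds in reverse order computes $\pi^{-1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABI86} N.~Alon, L.~Babai and A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms} 7, 1986.
\bibitem{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms} 3, 1992.
\bibitem{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5, 1994.
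\bibitem{AR16} B.~Applebaum and P.~Raykov. Fast pseudorandom functions based on expander graphs. \emph{TCC}, 2016.
\bibitem{BEGKN94} M.~Blum, W.~Evans, P.~Gemmell, S.~Kannan and M.~Naor. Checking the correctness of memories. \emph{Algorithmica} 12, 1994.
\bibitem{BIPSW18} D.~Boneh, Y.~Ishai, A.~Passel\`egue, A.~Sahai and D.~Wu. Exploring crypto dark matter: new simple PRF candidates and their applications. \emph{TCC}, 2018.
\bibitem{BIR26} M.~Brehm, Y.~Ishai and N.~Resch. Fast bounded-independence functions and their duals. arXiv:2606.07009, 2026.
\bibitem{BR26} M.~Brehm and N.~Resch. Linear time encodable binary code achieving GV bound with linear time encodable dual achieving GV bound. \emph{ITCS}, 2026.
\bibitem{Bur91} M.~Burger. Kazhdan constants for $\mathrm{SL}(3,\mathbb Z)$. \emph{J. Reine Angew. Math.} 413, 1991.
\bibitem{CHH24} C.-F.~Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478, 2024.
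\bibitem{CGH85} B.~Chor, O.~Goldreich, J.~H{\aa}stad, J.~Friedman, S.~Rudich and R.~Smolensky. The bit extraction problem or $t$-resilient functions. \emph{FOCS}, 1985.
\bibitem{FLY22} Z.~Fan, J.~Li and T.~Yang. The exact complexity of pseudorandom functions and the black-box natural proof barrier for bootstrapping results in computational complexity. \emph{STOC}, 2022.
\bibitem{GHP25} L.~Gretta, W.~He and A.~Pelecanos. More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. \emph{SODA}, 2025.
\bibitem{HR10} V.~T.~Hoang and P.~Rogaway. On generalized Feistel networks. \emph{CRYPTO}, 2010.
\bibitem{HKP84} H.~J.~Hoover, M.~Klawe and N.~Pippenger. Bounding fan-out in logical networks. \emph{J. ACM} 31, 1984.
\bibitem{IKOS08} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai. Cryptography with constant computational overhead. \emph{STOC}, 2008.
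\bibitem{KNR09} E.~Kaplan, M.~Naor and O.~Reingold. Derandomized constructions of $k$-wise (almost) independent permutations. \emph{Algorithmica} 55, 2009.
\bibitem{LF80} R.~Ladner and M.~Fischer. Parallel prefix computation. \emph{J. ACM} 27, 1980.
\bibitem{LR88} M.~Luby and C.~Rackoff. How to construct pseudorandom permutations from pseudorandom functions. \emph{SIAM J. Comput.} 17, 1988.
\bibitem{MNT93} Y.~Mansour, N.~Nisan and P.~Tiwari. The computational complexity of universal hashing. \emph{Theoret. Comput. Sci.} 107, 1993.
\bibitem{MV15} E.~Miles and E.~Viola. Substitution-permutation networks, pseudorandom functions, and natural proofs. \emph{J. ACM} 62, 2015.
\bibitem{MRS09} B.~Morris, P.~Rogaway and T.~Stegers. How to encipher messages on a small domain. \emph{CRYPTO}, 2009.
\bibitem{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.
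\bibitem{NR99} M.~Naor and O.~Reingold. On the construction of pseudorandom permutations: Luby--Rackoff revisited. \emph{J. Cryptology} 12, 1999.
\bibitem{Sha99} Y.~Shalom. Bounded generation and Kazhdan's property (T). \emph{Publ. Math. IH\'ES} 90, 1999.
\bibitem{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.} 33, 2004.
\bibitem{Spi96} D.~Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.
\bibitem{Vio09} E.~Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Comput. Complexity} 18, 2009.
\bibitem{WC81} M.~Wegman and J.~L.~Carter. New hash functions and their use in authentication and set equality. \emph{J. Comput. System Sci.} 22, 1981.
\end{thebibliography}

\appendix
\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:twise}]
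Let $H$ be $t$-wise independent with $w$ gates. Its outputs depend on at most $2w+r$ key bits, and its values at $t$ distinct inputs range over all $2^{tr}$ possibilities. So $2w+r\ge tr$. As $t\ge2$, this gives $4w\ge tr$, and in particular $w\ge1$.

Next we use the argument of~\cite{CGH85,ABI86}. The first output bit $H_1$ depends on at most $2w+1\le3w$ key bits. For each set $A\subseteq\F_2^n$ of size $\lfloor t/2\rfloor$, consider the function $c\mapsto(-1)^{\sum_{x\in A}H_1(c,x)}$ of these bits. By $t$-wise independence, these functions are pairwise orthogonal. They lie in a space of dimension at most $2^{3w}$, so
\[
2^{3w}\ge\binom{2^n}{\lfloor t/2\rfloor}\ge\Big(\frac{2^n}{t}\Big)^{t/3}\ .
\]
Hence $9w\ge t(n-\log t)$. Adding the two bounds gives $13w\ge S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:feistel}]
Put $p:=2kt\,2^{\lceil n/k\rceil-n}$. We say that two distinct points \emph{clash} in a round of type $j$ if they agree outside block $j$ when the round begins.

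First consider two distinct points at the start of two sweeps. We claim that they clash in round $j$ of the second sweep with probability at most $2^{n_j-n}$. The preceding $k-1$ rounds update each block $j'\ne j$ exactly once. A clash requires each of these rounds to leave the two points equal on the block it updates. Condition on everything before the round that updates $j'$. If the points differ outside block $j'$, they become equal on it with probability $2^{-n_{j'}}$. Otherwise they differ inside block $j'$, and they still do after the round. Multiplying over all $j'\ne j$ proves the claim.

Next, fix $i\le t$ and two tuples of distinct points $(x_1,\dots,x_{i-1},z)$ and $(x_1,\dots,x_{i-1},z')$. We couple their evolutions round by round. The first $i-1$ points make the same moves in both copies. The last points move as follows.
\begin{itemize}
\item If they are equal, they make the same move.
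\item If they are different and neither clashes with any of the first $i-1$ points, then each receives a uniform new block, independent of the moves of those points. We give both the same new block.
\item Otherwise, they move independently, conditioned on the moves of the first $i-1$ points.
\end{itemize}
Each copy has the correct transition law given the joint past. After a sweep in which neither last point clashes, the two last points are equal. By the claim and a union bound, the second sweep of a pair contains such a clash with probability at most $p$, whatever happened before that pair. So after $2s$ sweeps, the laws of the two tuples are within distance $p^s$.

Finally, let $\pi$ be the permutation computed by the $2s$ sweeps, and fix $(x_1,\dots,x_t)\in\Omega$. Let $\nu_i$ be the law of $(\pi(x_1),\dots,\pi(x_i))$, extended to an element of $\Omega$ by uniformly random new points. Apply the coupling with $z=x_i$, and with $z'$ uniform outside $\{x_1,\dots,x_{i-1}\}$ and independent of $\pi$. Given $\pi$, the point $\pi(z')$ is uniform outside $\{\pi(x_1),\dots,\pi(x_{i-1})\}$. Hence $\nu_i$ and $\nu_{i-1}$ are within distance $p^s$. Since $\nu_0$ is uniform on $\Omega$, the law $\nu_t$ is within distance $tp^s$ of uniform.
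\end{proof}

\end{document}
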